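# The sharp Sobolev stability time of the stratified rest state in the 2D inviscid Boussinesq system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how long a perturbation of size $\varepsilon$ in $H^s(\mathbb R^2)$ of the linearly stratified rest state stays small, for every $s>2$. For $s>21/10$, the shortest time in which the norm can reach $R\varepsilon$ is comparable to $(\varepsilon^{-1}\log R)^{4/3}$, uniformly for $2\le R\le\varepsilon^{-1}$. For $2<s\le 21/10$ and fixed $R$, this time is $\varepsilon^{-(4s+6)/(15-2s)+o(1)}$.

## 1. Introduction

Perturbations $U=(u_1,u_2,\rho)$ of the rest state with density $-x_2$ solve
$$
\partial_tu+u\cdot\nabla u+\nabla\Pi=-\rho e_2,\qquad \partial_t\rho+u\cdot\nabla\rho=u_2,\qquad \operatorname{div}u=0\quad\text{on }\mathbb R^2. \tag{1}
$$
Let $T_s(\varepsilon,R)$ be the supremum of the times $T$ such that every datum with $\|U(0)\|_{H^s}\le\varepsilon$ gives a solution in $C([0,T];H^s)$ with $\|U(t)\|_{H^s}\le R\varepsilon$.

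**Previous results.** Local theory gives the time scale $\varepsilon^{-1}$ for $s>2$ [CN], and the problem is ill-posed in $H^2$ [BM]. Elgindi and Widmayer [EW] reached $\varepsilon^{-4/3}$ for localized data. Wan [W] and Jurja and Ko [JK] removed the localization by using Strichartz estimates. To my knowledge, the best results for Sobolev data are:

- the lifespan $c\varepsilon^{-4/3}$ for $s>3$ [JK, Theorem 1.1];
- a logarithmic gain over $\varepsilon^{-1}$ for $2<s\le3$, due to Takada [Tak].

For very regular and localized data, Jurja and Widmayer [JW] reached $\varepsilon^{-2}$. Rotating analogues are in [DMX]. I know of no previous upper bound for $T_s$ with $s>2$.

**Theorem 1.**

**(a)** Let $s>21/10$. There are $c,C,\varepsilon_0>0$, depending only on $s$, such that for $0<\varepsilon\le\varepsilon_0$ and $2\le R\le\varepsilon^{-1}$,
$$
c\Big(\frac{\log R}{\varepsilon}\Big)^{4/3}\le T_s(\varepsilon,R)\le C\Big(\frac{\log R}{\varepsilon}\Big)^{4/3}.
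$$
The upper bound holds for every $s>2$.

**(b)** Let $2<s\le21/10$ and fix $R\ge2$. As $\varepsilon\to0$,
$$
T_s(\varepsilon,R)=\varepsilon^{-\alpha(s)+o(1)},\qquad \alpha(s)=\frac{4s+6}{15-2s}\in\Big(\frac{14}{11},\frac43\Big].
$$

In [JK] the right-hand sides of (1) carry a factor $\kappa>0$. The substitution $U\mapsto\kappa^{-1}U(t/\kappa)$ removes it. Part (a) with the largest $R$, and local theory when $\varepsilon/\kappa>\varepsilon_0$, therefore give the lifespan
$$
T\ge c_s\,\kappa^{1/3}\varepsilon^{-4/3}\big(\log(2+\kappa/\varepsilon)\big)^{4/3}\qquad(s>21/10).
$$
This improves both the lifespan and the regularity in [JK, Theorem 1.1]. Theorem 1 also shows that the exponent $4/3$ and the threshold $21/10$ are optimal for stability. In particular, the stability time of [JW] fails without localization, however large $s$ is. The upper bounds concern norm growth of smooth solutions. No blow-up is claimed.

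**Method and credit.** The lower bounds combine an interaction Morawetz estimate with Strichartz estimates in windows that move with the flow. Interaction Morawetz estimates come from [CKSTT, PV], and their use for quasilinear equations from [IT]. Subdividing time in Strichartz estimates comes from [BC, Tat].

The upper bounds use the parametric subharmonic instability of internal waves [M, D]; see [BFM] for a nonlinear result on viscous plane waves. We implement it with the short-wave method of [FV, LH] and with approximate solutions as in [G]. For (a), the unstable wave is a free wave packet. For (b), it is trapped by a jet whose profile is designed to suppress dispersion.

## 2. Preliminaries

Put $A(t)=\int_0^t\|\nabla U\|_\infty$. For $s>2$, the $H^s$ solution continues as long as $A$ is finite, and for some $C_s\ge1$,
$$
\|U(t)\|_{H^s}\le\|U(0)\|_{H^s}\,e^{C_sA(t)}; \tag{2}
$$
see [CN] and [JK, Proposition 2.2]. Let $\Lambda(\xi)=\xi_1/|\xi|$. The unknowns $Z^\pm=M^\pm U:=|\nabla|^{-1}\operatorname{curl}u\pm\rho$ of [JW] satisfy
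$$
(\partial_t\pm i\Lambda(D))Z^\pm=-M^\pm(u\cdot\nabla U). \tag{3}
$$
They determine $U$ through Riesz transforms. We will use
$$
u_1=\tfrac12\partial_2|\nabla|^{-1}(Z^++Z^-)=-\partial_2\Delta^{-1}\operatorname{curl}u,\qquad |\nabla\Lambda(\xi)|=|\xi_2|/|\xi|^2. \tag{4}
$$

Let $\chi$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\varphi(x)=\chi(x)-\chi(2x)$. Frequencies $N,\mu$ and angles $p,q\le1$ are dyadic. The symbol of $P_N$ is $\varphi(|\xi|/N)$, and $f_N=P_Nf$. Multiplying this symbol by $\varphi(\xi_2/(p|\xi|))$ or by $\chi(\xi_2/(p|\xi|))$ defines $P_{N,p}$ or $P_{N,\le p}$. By [JK, Theorem 3.4],
$$
\|e^{it\Lambda}f_N\|_{L^4_tL^\infty_x}\lesssim N\|f_N\|_2. \tag{5}
$$

Call a symbol $m$ *adapted to* $(N,p)$ if $m(N\zeta_1,pN\zeta_2)$ has uniformly bounded support and derivatives. The symbols of $P_{N,p}$ and $P_{N,\le p}$ are adapted. The kernel of an adapted symbol is $O_j(pN^2\langle(Nx_1,pNx_2)\rangle^{-j})$ for all $j$, and we have Bernstein's inequality $\|m(D)f\|_\infty\lesssim Np^{1/2}\|f\|_2$. Set
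$$
\Sigma_{N,p}=\{N/4\le|\xi|\le4N,\ \ pN/8\le|\xi_2|\le8pN\}.
$$
Given a large time $T$, fix a dyadic $p_0\sim T^{-1/2}$. Put $P^*_{N,p_0}=P_{N,\le p_0}$ and $P^*_{N,p}=P_{N,p}$ for $p>p_0$. Then $P_N=\sum_{p\ge p_0}P^*_{N,p}$.

**Lemma 2.** Let $f_z(t,x)$ be a family indexed by a measure space, with Fourier support in $\Sigma_{N,p}$. Suppose that $(\partial_t\pm i\Lambda)f_z=F_z$ on an interval of length at most $T$, and that
$$
\|f\|_{L^\infty_tL^2_{z,x}}\le d,\qquad \|F\|_{L^1_tL^2_{z,x}}\le Md,\qquad M\ge1.
$$
Then
$$
\|f\|_{L^1_tL^2_zL^\infty_x}\lesssim N\,(MT\log T/p)^{1/2}\,d.
$$
For $p=p_0$, this also holds with the support of $P^*_{N,p_0}$ in place of $\Sigma_{N,p}$.

*Proof.* The last statement is Bernstein's inequality. For the first, put $\xi=N(\zeta_1,p\zeta_2)$ and $\Phi(\zeta)=p^{-2}\Lambda(\xi)$. Then
$$
\nabla\Phi=\frac{\zeta_2(\zeta_2,-\zeta_1)}{(\zeta_1^2+p^2\zeta_2^2)^{3/2}},\qquad \det\nabla^2\Phi=-\frac{\zeta_2^2}{(\zeta_1^2+p^2\zeta_2^2)^3}.
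$$
So the phase is uniformly smooth and nondegenerate near the rescaled $\Sigma_{N,p}$. Stationary phase bounds the localized kernel of $e^{it\Lambda}$ by $CpN^2\langle p^2t\rangle^{-1}$. By $TT^*$ and Schur's test, the free evolution maps $L^2$ to $L^2_tL^\infty_x$ with norm $\lesssim N(\log T/p)^{1/2}$. We integrate the square of this bound in $z$.

Split the time interval into $\lceil M\rceil$ pieces, on each of which $\|F\|_{L^1_tL^2_{z,x}}\le d$. Apply Duhamel's formula on each piece, sum the squares, and use Cauchy–Schwarz in time. ∎

## 3. The lower bounds

Let $\sigma=s-2>0$. Throughout this section $U$ solves (1) on $[0,t_0]$, where $t_0\le T$, and
$$
\|U(t)\|_{H^s}\le E,\qquad T^{-1}\le E\le1,\qquad A(t_0)\le\log T. \tag{6}
$$
Time norms are over $[0,t_0]$. We set $E_N=\langle N\rangle^{-s}E$ and write $Z$ for either of $Z^\pm$. The symbol $\lessapprox$ denotes inequality up to a factor $C(\log T)^C$, with $C=C(s)$.

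If $m$ is adapted to $(N,p)$, then
$$
\|(\partial_t+u\cdot\nabla\pm i\Lambda)\,m(D)Z^\pm_N\|_2\lesssim p^{-1}A'(t)E_N. \tag{7}
$$
To see this, note that for a convolution kernel $\mathcal K$,
$$
[u\cdot\nabla,\mathcal K*]f(x)=\int(u(x)-u(y))\cdot\nabla\mathcal K(x-y)f(y)\,dy.
$$
This commutator has $L^2$ norm $\lesssim A'\,\||x|\nabla\mathcal K\|_1\|f\|_2$. By (3),
$$
F_N:=(\partial_t+u\cdot\nabla\pm i\Lambda)Z_N^\pm=[u\cdot\nabla,P_NM^\pm]U.
$$
The commutator bound handles the contribution of $U_{>N/8}$. The contribution of $U_{\le N/8}$ is $-P_NM^\pm(u_{>N/16}\cdot\nabla U_{\le N/8})$. Hence $\|F_N\|_2\lesssim A'E_N$. Commuting with $m(D)$, whose kernel has $\||x|\nabla\mathcal K\|_1\lesssim p^{-1}$, gives (7).

### 3.1. A bilinear estimate

Define
$$
G_{\mu,q}(t,y)=q^{3/2}\mu\sum_\pm\Big(\int\langle q\mu(x-y)\rangle^{-2}|P_{\mu,q}Z^\pm(t,x)|^2dx\Big)^{1/2}.
$$
By (4), the kernel bounds and Cauchy–Schwarz,
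$$
|\nabla^jP_{\mu,q}u_1(y+h)|\lesssim\mu^j\langle\mu h\rangle\,G_{\mu,q}(y),\qquad j=0,1. \tag{8}
$$

**Lemma 3.** There is a dyadic constant $C_0\ge1$ such that, if $q\ge C_0\mu/N$, then
$$
\|G_{\mu,q}Z_N\|_{L^2_{t,x}}\lessapprox\mu E_\mu E_N.
$$

*Proof.* Fix signs $\iota,\iota'$ and let $W(x,y)=P_{\mu,q}Z^\iota(x)\,Z^{\iota'}_N(y)$. Put
$$
\mathcal D=\partial_t+u(x)\cdot\nabla_x+u(y)\cdot\nabla_y+i\iota\Lambda(D_x)+i\iota'\Lambda(D_y),
$$
$$
w(\xi,\eta)=\frac\mu q\big(\iota\nabla\Lambda(\xi)-\iota'\nabla\Lambda(\eta)\big),\qquad W_j=w_j(D)W.
$$
Norms in this proof are in $L^2(\mathbb R^4)$. Each of $W,W_1,W_2$ is a sum of products $m(D)Z_\mu\otimes m'(D)Z_N$, with $m$ adapted to $(\mu,q)$ and $m'$ adapted to $(N,1)$. So (7) gives
$$
\|W\|+\|W_j\|\lesssim E_\mu E_N,\qquad \|\mathcal DW\|+\|\mathcal DW_j\|\lesssim q^{-1}A'E_\mu E_N.
$$

Let $r=C_1/(q\mu)$ with $C_1\ge1$, and let $\varpi=\langle(x-y)/r\rangle^{-1}$. For $C_0$ large, (4) gives $|w|\sim1$ on $\Sigma_{\mu,q}\times\{N/4\le|\eta|\le4N\}$. We recover $W$ from the $W_j$ with the multipliers $w_j/|w|^2$, cut off to this set. Their kernels are uniformly integrable and decay rapidly at scales at most $r$. Therefore, uniformly in $C_1$,
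$$
\|\varpi W\|^2\lesssim\sum_j\|\varpi W_j\|^2. \tag{9}
$$

The vector field $B(z)=z/(1+\langle z\rangle)$ satisfies $|\nabla^lB|\lesssim\langle z\rangle^{-l}$. Its derivative is symmetric, with eigenvalues $(1+\langle z\rangle)^{-1}$ and $\langle z\rangle^{-1}(1+\langle z\rangle)^{-1}$. Thus $\nabla B\ge\frac12\langle z\rangle^{-2}$. Set
$$
b_j=B_j((x-y)/r),\qquad I(t)=\operatorname{Re}\sum_j\langle b_jW,W_j\rangle.
$$
Then $|I|\lesssim E_\mu^2E_N^2$. Since $\mathcal D-\partial_t$ is skew-adjoint,
$$
I'=\operatorname{Re}\sum_j\langle[\mathcal D,b_j]W,W_j\rangle+O(q^{-1}A'E_\mu^2E_N^2).
$$
The transport part of $[\mathcal D,b_j]$ is $r^{-1}(u(x)-u(y))\cdot(\nabla B_j)((x-y)/r)$, which is $O(A')$.

In the dispersive part, both sides of the pairing are frequency localized. We may therefore replace the two copies of $\Lambda$ by smooth truncations to $|\xi|\sim\mu$ and $|\eta|\sim N$. Their kernels decay rapidly at scales at most $1/\mu\le r$. Taylor's formula for $b_j$ shows that this part of $[\mathcal D,b_j]W$ equals
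$$
\frac q{\mu r}\sum_l(\partial_lB_j)\big(\tfrac{x-y}r\big)W_l+\mathcal R_j,\qquad \|\varpi^{-1}\mathcal R_j\|\lesssim(\mu r)^{-2}\|\varpi W\|.
$$
Since $(\mu r)^{-2}=C_1^{-1}q/(\mu r)$, a large fixed $C_1$ lets us absorb the remainder using (9). We obtain
$$
I'\ge c\,q^2\|\varpi W\|^2-Cq^{-1}A'E_\mu^2E_N^2.
$$
Integration gives $q^3\int\|\varpi W\|^2dt\lessapprox E_\mu^2E_N^2$, which is the claim. ∎

### 3.2. Strichartz estimates in moving windows

**Proposition 4.** For $1\le N\le T^{1/\sigma}$ and $0<\beta\le1/4$,
$$
\|\nabla U_N\|_{L^1L^\infty}\lessapprox N^{-\sigma}ET^{3/4}+N^{\beta-\sigma}E^{(7+2\beta)/6}\,T^{(11-2\beta)/12}.
$$

*Proof.* Put $b=ET^{1/2}$. We first show that for each dyadic $K\in[1,T^{1/2}]$,
$$
\|Z_N\|_{L^1L^\infty}\lessapprox NE_N\Big(TK^{-1/2}+T^{3/4}\big(b\min(N,K)\big)^{1/4}\Big). \tag{10}
$$
Bernstein's inequality handles $P_{N,\le1/K}Z$. Fix $p>1/K$, and write $f=P_{N,p}Z=QZ_N$, where $Q$ is adapted to $(N,p)$.

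*The windows.* Let $\ell=K/N$, so that $1/\ell\le pN$. Let $X=X(t,z)$ be the flow of $\bar u=u_{\le1/\ell}$. It preserves area. Choose a Schwartz function $\chi_0$ with $\|\chi_0\|_2=1$ and Fourier support in $\{|\xi|\le1/8\}$. Define
$$
f_z(t,y)=\chi_0(y/\ell)\,f(t,y+X(t,z)),
$$
and give $z\in\mathbb R^2$ the measure $\ell^{-2}dz$. Each $f_z$ has Fourier support in $\Sigma_{N,p}$. Changing variables from $z$ to $X$ gives
$$
\|f_z\|_{L^2_{z,y}}=\|f\|_2,\qquad \|f\|_\infty\le\|f_z\|_{L^2_zL^\infty_y}.
$$
Moreover, $(\partial_t\pm i\Lambda)f_z$ equals
$$
\pm i[\Lambda,\chi_0(\cdot/\ell)]f(\cdot+X)+\chi_0(y/\ell)\Big(QF_N-\sum_{j=1}^2\partial_jQ\big[(u_j-\bar u_j(X))Z_N\big]\Big)(y+X). \tag{11}
$$

*The forcing.* On $\Sigma_{N,p}$ we have $|\nabla\Lambda|\lesssim p/N$. Plancherel's theorem in $(X,y)$ therefore bounds the first term of (11) in $L^2_{z,y}$ by $CpE_N/(N\ell)=CpE_N/K$. The term with $F_N$ has norm $O(A'E_N)$.

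The kernels of $\partial_1Q$ and $\partial_2Q$ have masses $O(N)$ and $O(pN)$, and decay rapidly at scales at most $\ell$. So the last two terms have norm $\lesssim NJ_1+pNJ_2$, where
$$
J_j^2=\iint\Big\langle\frac{x-X}\ell\Big\rangle^{-10}|u_j(x)-\bar u_j(X)|^2\,|Z_N(x)|^2\,dx\,\frac{dX}{\ell^2}.
$$
Since $|u(x)-\bar u(X)|\lesssim A'(\ell+|x-X|)$, we have $pN\int J_2\,dt\lessapprox pKE_N$.

For $J_1$, decompose $u_1$ into frequencies $\mu$.

- The frequencies $\mu>N/C_0$ have total $L^\infty$ norm $O(A'/N)$.
- The frequencies $\mu\le1/(NT)$ have total $L^\infty$ norm $O(1/(NT))$.
- For each of the remaining $O(\log T)$ frequencies, put $q_\mu=C_0\mu/N$. The second formula for $u_1$ in (4) gives $\|P_{\mu,\le q_\mu}u_1\|_\infty\lesssim A'q_\mu/\mu\lesssim A'/N$.
- For each such $\mu$ there remain $O(\log T)$ pieces $P_{\mu,q}u_1$ with $q>q_\mu$. By (8), each contributes at most $C\min(1,\mu\ell)\langle(x-X)/\ell\rangle^2G_{\mu,q}(x)$ to $|u_1(x)-\bar u_1(X)|$. Here we use the mean value theorem if $\mu\le1/\ell$. If $\mu>1/\ell$, the piece does not occur in $\bar u$.

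Lemma 3 and Cauchy–Schwarz in time now give
$$
N\int J_1\,dt\lessapprox E_N\Big(1+NT^{1/2}\sum_\mu\min(1,\mu\ell)\,\mu E_\mu\Big)\lesssim E_N\big(1+b\min(N,K)\big).
$$
In the last step, the sum is $O(E\min(1,\ell))$ because $s>2$.

*Conclusion.* Since $1\le pK\le pT/K$, the $L^1_tL^2_{z,y}$ norm of (11) is $\lessapprox(pT/K+b\min(N,K))E_N$. Lemma 2 yields
$$
\|f\|_{L^1L^\infty}\lessapprox NE_N\Big(TK^{-1/2}+\big(Tb\min(N,K)/p\big)^{1/2}\Big).
$$
Bernstein's inequality also gives $\|f\|_{L^1L^\infty}\lesssim NE_NTp^{1/2}$. Combine these bounds using $\min(x+y,z)\le x+\sqrt{yz}$, and sum over the $O(\log T)$ values of $p$. This proves (10).

Finally, let $L=(T/b)^{1/3}$, which lies in $[1,T^{1/2}]$ by (6). Take $K\sim L$ if $N\ge L$, and $K\sim T^{1/2}$ if $N<L$. In both cases the bracket in (10) is
$$
\lesssim T^{3/4}+TL^{-1/2}\min(1,N/L)^{1/4}\le T^{3/4}+TL^{-1/2}(N/L)^\beta.
$$
Substituting $L=(T^{1/2}/E)^{1/3}$ finishes the proof. ∎

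The other frequencies are easier. We have $\|u\cdot\nabla U\|_{L^1L^2}\le EA(t_0)$. Duhamel's formula with (5) for low frequencies, and Bernstein's inequality for high frequencies, give
$$
\sum_{N\le1}\|U_N\|_{L^1L^\infty}\lessapprox ET^{3/4},\qquad \sum_{N>T^{1/\sigma}}\|\nabla U_N\|_{L^1L^\infty}\lesssim E. \tag{12}
$$

### 3.3. The lower bound in Theorem 1(b)

Let $\sigma\le1/10$ and $1<\alpha'<\alpha(s)$. Take $T=\varepsilon^{-\alpha'}$ and $E=2\varepsilon$. As long as $C_sA(t_0)\le\log2$, (2) implies (6). Proposition 4 with $\beta=\sigma$, together with (12), gives
$$
A(t_0)\lessapprox\varepsilon T^{3/4}+\varepsilon^{(2s+3)/6}\,T^{(15-2s)/12}.
$$
Both terms are positive powers of $\varepsilon$. By continuity, for small $\varepsilon$ the solution exists on $[0,T]$ with norm at most $2\varepsilon$. ∎

### 3.4. The lower bound in Theorem 1(a)

Let $\sigma>1/10$. Assume (6) and $H:=ET^{3/4}\ge1$. Let $U^{\rm lin}$ be the linear solution with the same datum. We show that the nonlinear part of $U$ gains a power of $T$ in $L^1L^\infty$.

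By (12), $\|U\|_{L^1L^\infty}\lessapprox H+A(t_0)\lessapprox H$. The tame product estimate for $u\cdot\nabla U=\partial_1(u_1U)+\partial_2(u_2U)$ then gives
$$
\|P_N(u\cdot\nabla U)\|_{L^1L^2}\lessapprox\langle N\rangle^{1-s}EH.
$$
By (4) and Lemma 2,
$$
\|u_1\|_{L^1L^\infty}\lessapprox\sum_N\sum_{p\ge p_0}p\cdot N(T/p)^{1/2}\langle N\rangle^{1-s}EH\lesssim H^2T^{-1/4}.
$$
The divergence form now gives
$$
\|P^*_{N,p}(u\cdot\nabla U)\|_{L^1L^2}\lessapprox NE\,(H^2T^{-1/4}+pH).
$$
Apply Lemma 2 to $U-U^{\rm lin}$, which vanishes initially. Since $p^{-1/2}\lesssim T^{1/4}$, we obtain
$$
\|\nabla P_N(U-U^{\rm lin})\|_{L^1L^\infty}\lessapprox N^3T^{1/2}EH^2=N^3H^3T^{-1/4}.
$$

For $N\le T^{1/24}$, use this estimate and apply (5) to $U^{\rm lin}$. For larger $N$, use (12) and Proposition 4 with $\beta=1/10$, whose last term is then $N^{1/10-\sigma}H^{6/5}$. With $c_1=\min\{1/8,(\sigma-1/10)/24\}$, the result is
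$$
A(t_0)\le C\varepsilon\,t_0^{3/4}+C(\log T)^CH^3T^{-c_1}. \tag{13}
$$

Take $T=(\eta\,\varepsilon^{-1}\log\varepsilon^{-1})^{4/3}$ and $E=\varepsilon^{1-c_1/3}$, and make the bootstrap assumption
$$
C_sA(t_0)\le\tfrac{c_1}3\log\varepsilon^{-1}.
$$
For small $\varepsilon$ we have $H\ge1$, and (6) holds by (2). The last term of (13) is $\lessapprox\varepsilon^{c_1/3}$, and the first is at most $C\eta\log\varepsilon^{-1}$. So the bootstrap closes for a small $\eta=\eta(s)$. By (2) and (13),
$$
\|U(t)\|_{H^s}\le\tfrac32\,\varepsilon\exp(C\varepsilon t^{3/4})\qquad(0\le t\le T).
$$
This gives the lower bound for all $2\le R\le\varepsilon^{-1}$. ∎

## 4. Two tools for the upper bounds

A *smooth solution* is one in $C([0,T];H^m)$ for all $m$. For a field $W=(W_1,W_2,W_3)$ we write $W_u=(W_1,W_2)$. The Leray projection $\mathbb P$ acts on these two components.

**Lemma 5 (parametric instability).** There is an absolute constant $\eta_0>0$ with the following property. Let $U$ be a smooth solution on $[0,T]$ and let $X(t)$ be a particle trajectory. Suppose that $0<a\le\eta_0$, that $|\omega-1|\le\eta_0$, and that along $X$, for all $t\le T$,
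$$
|\nabla\rho-a\sin(\omega t)e_1|\le\eta_0a,\qquad \Big|\int_0^t\partial_2u_1\Big|\le\eta_0a,\qquad \int_0^T|\partial_2u_1|\le1. \tag{14}
$$
Then for all $s>2$ and $\varepsilon>0$ there is a smooth solution $\tilde U$ on $[0,T]$ with
$$
\|\tilde U(0)-U(0)\|_{H^s}\le\varepsilon/2,\qquad \|\tilde U(T)\|_{H^s}\ge c_s\,\varepsilon\,e^{aT/4}.
$$

*Proof.* **The phase.** Let $D_t=\partial_t+u\cdot\nabla$, and let $S$ solve $D_tS=0$ with linear initial datum. Put $k=\nabla S$, $k^\perp=(-k_2,k_1)$, and $m=e_2-\nabla\rho$. Since $D_t(x_2-\rho)=0$, both $k$ and $m$ solve $D_tk_j=-\partial_ju\cdot k$. Hence $k^\perp\cdot m$ is constant along trajectories, and
$$
D_t(k_2/m_2)=-(k^\perp\cdot m)\,\partial_2u_1/m_2^2.
$$
Put $c=\omega/2$ and $d=\sqrt{1-c^2}$. Choose $k(0)$ so that $k^\perp\cdot m=c$ and $k_2/m_2=d$ at $X(0)$. Note that $k$ vanishes nowhere. Along $X$, (14) gives $m_2=1+O(\eta_0a)$ and then $k_2/m_2=d+O(\eta_0a)$. Therefore
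$$
k_1=c-da\sin\omega t+O(\eta_0a),\qquad k_2=d+O(\eta_0a). \tag{15}
$$

**The amplitude.** Let $(\Omega,r)$ solve
$$
D_t\Omega=-k_1r,\qquad D_tr=\frac{k^\perp\cdot m}{|k|^2}\,\Omega. \tag{16}
$$
Along $X$, write $\Omega+ir=e^{ict}w$. By (15),
$$
\dot w=iad\sin(\omega t)\Big[(c^2-\tfrac12)w+(c^2+\tfrac12)e^{-i\omega t}\bar w\Big]+O(\eta_0a|w|).
$$
The main term equals $a\nu\bar w+aB(t)w$. Here $\nu=\frac d2(c^2+\frac12)$, and $B$ is a periodic real-linear map of mean zero. The variable $\tilde w=w-a(\int_0^tB)w$ satisfies
$$
\dot{\tilde w}=a\nu\,\overline{\tilde w}+O(\eta_0a|\tilde w|).
$$
At $\omega=1$ we have $2\nu=3\sqrt3/8>1/2$. So for small $\eta_0$,
$$
\frac d{dt}\operatorname{Re}(\tilde w^2)\ge\frac a2|\tilde w|^2\ge\frac a2\operatorname{Re}(\tilde w^2).
$$
If $w(0)=1$, it follows that $|w(T)|\ge\frac12e^{aT/4}$.

Now solve (16) with datum $(\zeta,0)$, where $\zeta\in C_c^\infty$ is real, $\|\zeta\|_2=1$, and $\zeta$ is supported very close to $X(0)$. By continuity and incompressibility, $|k|\in[1/2,2]$ on the support of $(\Omega,r)$, and $\|(\Omega,r)(T)\|_2\ge\frac14e^{aT/4}$.

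**The nonlinear solution.** For large $\lambda$, define
$$
V^\lambda=\lambda^{-s}\Big(\lambda^{-1}\nabla^\perp\big(\Omega|k|^{-2}\sin\lambda S\big),\ r\cos\lambda S\Big).
$$
Its leading part is $\lambda^{-s}(v,r)\cos\lambda S$, where $v=\Omega k^\perp/|k|^2$. Equations (16) are equivalent to
$$
k^\perp\cdot(D_tv+v\cdot\nabla u+re_2)=0,\qquad D_tr+v\cdot\nabla\rho=v_2.
$$
An amplitude parallel to $k$, multiplied by $\cos\lambda S$, is a gradient up to $O(\lambda^{-1})$. The terms quadratic in $V^\lambda$ are $O(\lambda^{1-2s})$. So for fixed $\theta>0$, the field $U+\theta V^\lambda$ solves (1) up to an $L^2$ residual $O(\lambda^{-s-1})$. Here constants may depend on everything except $\lambda$.

Let $U^\lambda$ be the exact solution with the same datum, and let $W=U^\lambda-U-\theta V^\lambda$. The $L^2$ energy estimate gives $\|W\|_2\lesssim\lambda^{-s-1}$. As long as $\|\nabla W\|_\infty\le1$, (2) gives $\|W\|_{H^{s+1}}\lesssim\lambda$. By interpolation, $\|W\|_{H^s}\lesssim\lambda^{-1/(s+1)}$. Hence for large $\lambda$ the solution $U^\lambda$ exists on $[0,T]$, and $W\to0$ in $H^s$.

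As $\lambda\to\infty$, $V^\lambda(t)$ tends weakly to $0$ in $H^s$, and $\|V^\lambda(t)\|_{H^s}\to2^{-1/2}\||k|^s(v,r)(t)\|_2$. Take $\theta=2^{-s-2}\varepsilon$ and $\tilde U=U^\lambda$ with $\lambda$ large. ∎

For $1\le h_2\le h_1$, put $D_h=(h_1^{-1}\partial_1,h_2^{-1}\partial_2)$ and
$$
\|W\|_{(m)}^2=\sum_{j\le m}\|D_h^jW\|_2^2,\qquad |W|_{(m)}=\max_{j\le m}\|D_h^jW\|_\infty.
$$
Rescaling the Sobolev embedding gives $|W|_{(m-2)}\lesssim(h_1h_2)^{1/2}\|W\|_{(m)}$.

**Lemma 6 (approximate solutions).** For $m\ge3$ there are $C_m,c_m>0$ with the following property. Let $\bar U$ be smooth, with $\operatorname{div}\bar u=0$, and let it solve (1) on $[0,T]$ up to a residual $\mathcal R$. Suppose that
$$
|\nabla\bar U|_{(m)}+\frac{h_1}{h_2}|\nabla\bar u_1|_{(m)}\le\frac\Gamma T,\qquad e^{C_m\Gamma}\int_0^T\|\mathcal R\|_{(m)}\le w,\qquad Th_1(h_1h_2)^{1/2}w\le c_m.
$$
Then the solution $U$ with datum $\bar U(0)$ is smooth on $[0,T]$, and $\|U-\bar U\|_{(m)}\le2w$.

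*Proof.* The difference $W=U-\bar U$ solves the linearization of (1) at zero, with forcing
$$
\mathcal F=-\mathbb P\big[(\bar u+W_u)\cdot\nabla W+W_u\cdot\nabla\bar U+\mathcal R\big]. \tag{17}
$$
The linear part and the transport term are skew-adjoint. Write $\bar u\cdot\nabla=(h_1\bar u_1,h_2\bar u_2)\cdot D_h$. The commutators with powers of $D_h$ have coefficients $h_iD_h^j\bar u_i$ with $1\le j\le m$, and these are $O(\Gamma/T)$. The rescaled Moser inequality handles $W_u\cdot\nabla W$. Thus
$$
\frac d{dt}\|W\|_{(m)}\le C_m\Big(\frac\Gamma T+h_1(h_1h_2)^{1/2}\|W\|_{(m)}\Big)\|W\|_{(m)}+\|\mathcal R\|_{(m)}.
$$
Gronwall's inequality and continuity finish the proof. ∎

## 5. The upper bound in Theorem 1(a)

Let $s>2$. Fix a real even function $\Psi$ with $\partial_1^2\Psi(0)=1$ and $\hat\Psi\in C_c^\infty(\{1<|\xi_1|<2,\ |\xi_2|<1\})$. Set
$$
T=\Theta(\varepsilon^{-1}\log R)^{4/3},\qquad \delta=(\eta_1/T)^{1/2},\qquad a=c\,\varepsilon\,\delta^{1/2},
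$$
and take the datum
$$
u(0)=a\nabla^\perp[\Psi(x_1,\delta x_2)],\qquad \rho(0)=0.
$$
Here $\eta_1\ll\eta_0$ is fixed, and $c=c(s)$ is so small that $\|U(0)\|_{H^s}\le\varepsilon/2$. We have $aT=c\eta_1^{1/4}\Theta^{3/4}\log R$. Choose $\Theta=\Theta(s)$ so that $aT\ge1$ and $c_se^{aT/4}>R$ for all $R\ge2$. Since $R\le\varepsilon^{-1}$, we also have $aT\lesssim\log T$.

The datum is odd in $x$, and (1) preserves this symmetry. So $X\equiv0$ is a trajectory. By Lemma 5, it suffices to prove existence on $[0,T]$ and (14) with $\omega=1$.

The linear solution $U^{(1)}$ has stream function $\cos(t\Lambda)\psi_0$ and density $\Lambda^{-1}\sin(t\Lambda)\partial_1\psi_0$, where $\psi_0=a\Psi(x_1,\delta x_2)$. On its Fourier support, $|\Lambda|=1+O(\delta^2)$. So for $t\le T$ and small $\varepsilon$,
$$
\nabla\rho^{(1)}(t,0)=a\sin(t)\,e_1+O(\eta_1a),\qquad T\|\partial_2u_1^{(1)}\|_\infty\lesssim Ta\delta^2=\eta_1a. \tag{18}
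$$

For $j\ge2$, let $U^{(j)}$ solve the linear system with zero datum and forcing $-\sum_{i+l=j}\mathbb P(u^{(i)}\cdot\nabla U^{(l)})$. Its Fourier support lies in $Q_j=\{|\xi_1|\le2j,\ |\xi_2|\le j\delta\}$. For $\xi,\eta\in Q_j$, incompressibility gives
$$
|\hat u^{(i)}(\eta)\cdot(\xi-\eta)|\lesssim_j\frac\delta{|\eta|}|\hat u^{(i)}(\eta)|.
$$
Also $\int_{Q_j}|\eta|^{-1}d\eta\lesssim_j\delta\log T$. The linear propagator is unitary at each frequency, so induction gives
$$
\|\hat U^{(j)}\|_\infty\lesssim_ja\delta^{-1}\vartheta^{j-1},\qquad \vartheta:=aT\delta\log T\le T^{-1/3}.
$$
Since $|\hat u_1|\le|\xi_2||\xi|^{-1}|\hat u|$, we deduce
$$
\|U^{(j)}\|_{W^{5,\infty}}\lesssim_ja\vartheta^{j-1},\qquad T\|\partial_2u_1^{(j)}\|_\infty\lesssim_ja\vartheta^{j-1}\log T. \tag{19}
$$

The sum $\bar U=\sum_{j\le J}U^{(j)}$ has residual $O_J(\vartheta^J)$ in $L^1_tH^4$. Apply Lemma 6 with $h_1=h_2=1$ and $m=4$. Once $\varepsilon$ is small in terms of $J$, we may take $\Gamma\le CaT\le C'\log T$ with $C'$ independent of $J$. For a large fixed $J$, the exact solution therefore exists on $[0,T]$ and satisfies $\|U-\bar U\|_{H^4}\le T^{-3}$. Since $a\ge1/T$, (18) and (19) imply (14). ∎

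This also proves the upper bound in (b) for $s=21/10$.

## 6. The upper bound in Theorem 1(b)

### 6.1. A jet profile with almost no dispersion

**Lemma 7.** For every $n$ there is a real $v\in C^\infty(\mathbb R)$, equal to $0$ near $0$ and to $-|y|$ for large $|y|$, with the following property. For $k$ near $1$, the largest eigenvalue $\mu(k)$ of
$$
\frac1{2k^2}\phi''+kv\phi=\mu\phi \tag{20}
$$
satisfies $\mu(k)-\mu(1)=O(|k-1|^{n+1})$. The eigenfunction $\phi_k$, normalized by $\phi_k(0)=1$, is a smooth Schwartz-valued function of $k$.

*Proof.* For real $g\in L^\infty$, consider $\frac1{2k^2}\partial_y^2+k(g-|y|)$ on the domain $\{\phi\in H^2:y\phi\in L^2\}$. This operator is self-adjoint, bounded above, and has compact resolvent. Its largest eigenvalue $\mu(k,g)$ is simple and has a strictly positive eigenfunction. Both depend smoothly on $(k,g)$, by perturbation theory for simple eigenvalues [K].

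For $g=0$, the dilation $y\mapsto ky$ shows that $\mu(k,0)$ is independent of $k$. The $L^2$-normalized eigenfunction is $k^{1/2}\phi(ky)$, where $\phi$ is an Airy function on each half-line. So the map $\mathcal J(g)=(\partial_k^j\mu(1,g))_{j=1}^n$ satisfies $\mathcal J(0)=0$ and
$$
d\mathcal J(0)g=\Big(\partial_k^j\big|_{k=1}\int g(y)\,k^2\phi(ky)^2\,dy\Big)_{j=1}^n.
$$

This differential maps $C_c^\infty(0,\infty)$ onto $\mathbb R^n$. Otherwise $f(y)=y^2\phi(y)^2$ would solve a nontrivial Euler equation $\sum_{j=1}^nc_jy^jf^{(j)}=0$ on $(0,\infty)$. In the variable $\log y$ this equation has constant coefficients. Hence no nonzero solution can decay, with its derivatives, faster than every power of $y$. But $f$ does.

Choose $g_1,\dots,g_n\in C_c^\infty(0,\infty)$ on whose span $d\mathcal J(0)$ is invertible. The function $g_0=|y|\chi(y/h)$ tends to $0$ in $L^\infty$ as $h\to0$. For small $h$, the implicit function theorem gives numbers $c_j$ with $\mathcal J(g_0+\sum c_jg_j)=0$. Take $v=-|y|+g_0+\sum c_jg_j$.

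Finally, $v$ is smooth, has bounded derivatives, and tends to $-\infty$. Weighted energy estimates for (20) and its $k$-derivatives therefore give the Schwartz bounds. ∎

### 6.2. Parameters

Fix $2<s<21/10$ and $R\ge2$. Let $\tau=(2s+3)/3\in(7/3,12/5)$. Fix $0<\eta<1-5\tau/12$, so that $\eta<1/36$. Fix $n\ge2/\eta$ and take $v$ from Lemma 7. Choose $\Theta\ge1$ with $c_se^{\Theta/4}>R$. Constants below may depend on these choices. For $L\to\infty$, set
$$
T=L^\tau,\quad \gamma=L^{-3},\quad a=\Theta/T,\quad Y=L^\eta,\quad K=Y^2T/L^2,\quad \delta=\gamma^2Y^6T^{1/2}.
$$
Then
$$
1\le K\le L^{1/2},\qquad \delta\le L^{-9/2},\qquad T^2\delta=Y^6T^{5/2}L^{-6}\to0. \tag{21}
$$

### 6.3. A jet of finite energy

We localize the steady jet $U^{\rm jet}=(\gamma v(x_2),0,0)$. Let $F^{(2n+1)}=-v$, and put
$$
\Phi=\chi\Big(\frac{x_1}{TY^2}\Big)\chi\Big(\frac{x_2}Y\Big)F(x_2).
$$
Then $|\partial_1^i\partial_2^l\Phi|\lesssim(TY^2)^{-i}Y^{(2n+2-l)_+}$. Define
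$$
\psi=\gamma\sum_{j=0}^n\frac{(-1)^jt^{2j}}{(2j)!}\partial_1^{2j}\partial_2^{2n-2j}\Phi,\qquad
\Pi=\gamma\sum_{j=1}^n\frac{(-1)^jt^{2j-1}}{(2j-1)!}\partial_1^{2j-1}\partial_2^{2n-2j+1}\Phi,
$$
$$
\bar U^S=(-\partial_2\psi,\ \partial_1\psi,\ -\partial_2\Pi-\partial_t\partial_1\psi).
$$
This field equals $U^{\rm jet}$ on $\{|x|\le Y\}$, and its support has area $O(TY^3)$. For $t\le T$,
$$
|\partial_t^i\partial_1^j\partial_2^l(\psi,\Pi)|\lesssim\gamma Y^2T^{-i-j}.
$$
The linear momentum equations hold exactly. The linear density equation has residual
$$
-\partial_t^2\partial_1\psi-\gamma\frac{(-1)^nt^{2n}}{(2n)!}\partial_1^{2n+1}\Phi=O(\gamma Y^2T^{-3}+\gamma Y^{-2n}T^{-1}).
$$
Each quadratic term contains one $\partial_1$, so it is $O(\gamma^2Y^4/T)$. Hence the full residual and its spatial derivatives are $O(\gamma^2Y^4/T)$, and its $L^1_tH^7$ norm is $O(\delta)$.

Apply Lemma 6 with $h_1=h_2=1$ and $m=7$, noting that $\gamma Y^2T\to0$ and $T\delta\to0$. We get a smooth solution $U^S$ on $[0,T]$ with
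$$
\|U^S(0)\|_{H^s}\lesssim\gamma Y^4T^{1/2},\qquad \|U^S\|_{W^{5,\infty}}\lesssim\gamma Y^2,\qquad \|U^S-U^{\rm jet}\|_{W^{5,\infty}(|x|\le Y)}\lesssim\delta. \tag{22}
$$

### 6.4. A trapped wave

Put $\omega=1+L^{-2}\mu(1)$ and $\varsigma=\omega-L^{-2}kv(x_2)$. With $\phi_k=\phi_k(x_2)$, consider the divergence-free modes and pressures
$$
\mathcal V_k=\Big(\frac{i\phi_k'}{Lk},\ \phi_k,\ i(2-\varsigma)\phi_k\Big)e^{i(Lkx_1-\omega t)},\qquad
\Pi_k=\frac{i(\varsigma\phi_k'+L^{-2}kv'\phi_k)}{L^2k^2}\,e^{i(Lkx_1-\omega t)}.
$$
On these modes $\partial_t+\gamma v\partial_1$ acts as $-i\varsigma$. Insert them in the linearization of (1) at $U^{\rm jet}$. By (20), the three residuals, without the exponential factor, are
$$
0,\qquad 2iL^{-2}(\mu(k)-\mu(1))\phi_k+O(L^{-4}),\qquad -(1-\varsigma)^2\phi_k.
$$
For $|k-1|\le1/Y$ all three are $O(L^{-4})$ in the Schwartz topology, because $Y^{-n}\le L^{-2}$.

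Choose a real $g\in C_c^\infty(-1,1)$ with $\int g=1$, and set
$$
V=\frac aL\operatorname{Im}\int\mathcal V_k\;Yg(Y(k-1))\,dk.
$$
Integration by parts in $k$ gives, for all $j,l,M$,
$$
\big|(L^{-1}\partial_1)^j\partial_2^l\,(LV_1,V_2,V_3)\big|\lesssim\frac aL\,\langle(Lx_1/Y,\,x_2)\rangle^{-M}. \tag{23}
$$

From now on $h_1=L$ and $h_2=K$. Put $\bar U=U^S+V$ and $d=aL^{-3/2}Y^{1/2}$, so that $\|V\|_{(5)}\lesssim d$. The residual of $\bar U$ has three parts, which we measure in $\|\cdot\|_{(4)}$.

- The residual of the modes is $O(L^{-4}d)$, by Plancherel's theorem in $x_1$.
- The interaction of $V$ with $U^S-U^{\rm jet}$ is $O(L\delta d)$, by (22) and (23). The region $|x|>Y$ contributes less than any power of $L^{-1}$, by (23).
- The self-interaction $V_1\partial_1V+V_2\partial_2V$ is $O(ad/L)$, by (23).

Each part is $O(d/(LT))$. Moreover,
$$
|\nabla\bar U|_{(4)}+\frac LK|\nabla\bar u_1|_{(4)}\lesssim a+\frac LK\Big(\gamma Y^2+\frac aL\Big)\lesssim\frac1T.
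$$
Put $w=aL^{-5/2}Y$. Then $d/L\le w$ and $(LK)^{1/2}w\le aL^{-3/2}$, so Lemma 6 applies. It gives a smooth solution $U=U^S+V+W$ on $[0,T]$, with $W(0)=0$ and
$$
\|W\|_{(4)}\lesssim w,\qquad \|W\|_\infty\lesssim aL^{-3/2},\qquad \|\nabla W\|_\infty\lesssim aL^{-1/2}. \tag{24}
$$

### 6.5. Verification of the instability criterion

We need a better bound on $\partial_2W_1$. Since $L|\bar u|_{(3)}\lesssim K/T$, the forcing (17) satisfies $\int_0^T\|\mathcal F\|_{(3)}\lesssim Kw$. On the support of $P^*_{N,p}$,
$$
\langle(\xi_1/L,\xi_2/K)\rangle\gtrsim1+N/L+pN/K.
$$
For $p=p_0$ this uses $p_0\lesssim1/L$. Apply Lemma 2 to $P^*_{N,p}M^\pm W$, with the parameter $M$ of that lemma comparable to $K$. By (4), passing to $\partial_2W_1$ contributes a factor $Np^2$. Hence
$$
\begin{aligned}
\|\partial_2W_1\|_{L^1L^\infty}&\lesssim(KT\log T)^{1/2}\,w\sum_{N,p}\frac{N^{1/2}(pN)^{3/2}}{(1+N/L+pN/K)^3}\\
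&\lesssim(LT\log T)^{1/2}K^2w=a\,(\log T)^{1/2}\,Y^5T^{5/2}L^{-6}=o(a),
\end{aligned}\tag{25}
$$
where the last step uses (21).

Let $X$ be the trajectory starting at $0$. While $X$ stays in a small fixed ball on which $U^{\rm jet}=0$, (22)–(24) give $|\dot X_1|\lesssim aL^{-3/2}$ and $|\dot X_2|\lesssim a/L$. Since $aT=\Theta$, the trajectory stays in that ball up to time $T$, and
$$
L|X_1|+|X_2|\lesssim L^{-1/2}.
$$
The formula for $V$ and the normalization $\phi_k(0)=1$ give $\nabla V_3(t,X)=a\sin(\omega t)e_1+o(a)$. The contributions of $U^S$ and $W$ to $\nabla\rho(t,X)$ are $o(a)$. This proves the first condition in (14).

The contributions of $U^S$ and $W$ to $\int_0^T|\partial_2u_1(t,X)|\,dt$ are $o(a)$, by (21), (22) and (25). By (23),
$$
\partial_2V_1(t,X)=\partial_2V_1(t,0)+O(aL^{-5/2}).
$$
The first term is a pure oscillation of frequency $\omega$ and amplitude $O(aL^{-2})$, so its primitive is $O(aL^{-2})$. The second has $L^1_t$ norm $O(aTL^{-5/2})=o(a)$. Finally, $\int_0^T|\partial_2V_1(t,X)|\,dt\lesssim L^{-2}$. So (14) holds for large $L$.

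### 6.6. Conclusion

By (22), (23) and the choice of $\tau$,
$$
\|U(0)\|_{H^s}\lesssim\gamma Y^4T^{1/2}+aL^{s-3/2}Y^{1/2}\lesssim L^{4\eta-(15-2s)/6}.
$$
Given small $\varepsilon$, define $L$ by $\varepsilon=L^{5\eta-(15-2s)/6}$. Then $\|U(0)\|_{H^s}\le\varepsilon/2$. Lemma 5 gives a smooth solution with initial norm at most $\varepsilon$ and norm greater than $R\varepsilon$ at time $T$. Therefore
$$
T_s(\varepsilon,R)\le L^\tau=\varepsilon^{-(4s+6)/(15-2s-30\eta)}.
$$
Since $\eta>0$ can be taken arbitrarily small, the proof of Theorem 1 is complete. ∎
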